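\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\W}{\nabla^{\rm W}}

\title{Twistor Spinors and Special Holonomy on Closed CR Manifolds,\\ and Obstruction Flat Domains in $\CC^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
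We classify the closed, strictly pseudoconvex CR manifolds of dimension at least five with special CR holonomy. They are spherical, or Sasakian of one of two kinds, or sphere bundles over K\"ahler--Einstein orbifolds which collapse along the boundary. We show that CR twistor spinors of non-extremal weight are parallel tractor forms, and we classify the closed manifolds which carry them. In every CR dimension $m\geq3$ there are non-spherical examples, with twistor spinors that have zeros. For every $N\geq6$ the collapsing construction also yields a bounded, strictly pseudoconvex domain in $\CC^N$ with non-spherical boundary whose Cheng--Yau solution is smooth up to the boundary.

\medskip\noindent
\emph{Key words:} CR holonomy; twistor spinors; Sasakian manifolds; Cheng--Yau metric; obstruction flatness

\noindent
\emph{2020 Mathematics Subject Classification:} 32V05; 53C27; 53C29; 32Q20; 32W20
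\end{abstract}

\section{Introduction}\label{Sec1}

The twistor equation
\[
\nabla_X\phi+\tfrac1n\,X\cdot D\phi=0
\]
of Riemannian geometry is well understood on closed spin manifolds. After a conformal change every solution is a sum of Killing spinors, and a solution can have a zero only on the round sphere (see \cite{Lich}). B\"ar's cone construction \cite{Bar} then relates the underlying manifolds to Berger's list. This is a part of the theory of \emph{conformal holonomy}. The closed Riemannian manifolds with decomposable conformal holonomy were classified by Armstrong and Leitner \cite{AL}. Their list contains a further family, the \emph{collapsing sphere products} of \cite{Le10}.

On a strictly pseudoconvex CR manifold of CR dimension $m$, Leitner \cite{Le21} finds CR invariant components of the Kohn--Dirac operator and of the twistor operator, one for each weight $\ell\in\{-m,-m+2,\dots,m\}$. The kernel of the former is a Kohn--Rossi group. Two questions about the latter are left open there. Is the twistor equation of \emph{non-extremal} weight $\ell\neq\pm m$ equivalent to parallel transport for some connection? And which closed manifolds carry solutions? The closed examples in \cite{Le21} are the standard sphere and manifolds with parallel spinors. Habib and Leitner \cite{HL} study the twistor spinors which occur in the limiting case of an eigenvalue estimate. They show that the Webster--Ricci tensor then has at most two eigenvalues, and they give examples.

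We answer both questions, without any assumption on curvature or torsion. The twistor connection turns out to be the normal tractor connection on an exterior power of the standard tractor bundle (Theorem~\ref{prolong}). So twistor spinors reduce the \emph{CR holonomy}, which is a subgroup of ${\rm PU}(m+1,1)$. Our main result, Theorem~\ref{holonomy}, determines all closed manifolds on which such a reduction occurs. \emph{A closed, non-spherical, strictly pseudoconvex CR manifold with $m\geq2$ has holonomy ${\rm PU}(m+1,1)$ unless it is}
\begin{enumerate}\itemsep0pt
\item[(A)] \emph{Sasakian with Ricci-flat transverse metric, or}
\item[(B)] \emph{Sasakian with a transverse metric that is locally a product of K\"ahler--Einstein metrics of dimensions $a-1$ and $b$, with Einstein constants $a$ and $-(b+1)$, or}
\item[(C)] \emph{an $S^{2a-1}$-bundle over a complete K\"ahler--Einstein orbifold of dimension $b$, whose fibers collapse to points over the boundary.}
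\end{enumerate}
Here $a+b=m+1$, and all these manifolds do have smaller holonomy. From this we obtain the list of closed manifolds with twistor spinors, the spherical ones included (Theorem~\ref{twistor}). In contrast to the Riemannian case, there are closed, simply connected, non-spherical manifolds with twistor spinors that have zeros.

The family (C) bears on a question in several complex variables. The Cheng--Yau solution \cite{CY} of Fefferman's equation \cite{Fef} on a strictly pseudoconvex domain has, in general, a logarithmic singularity at the boundary (see \cite{Gr,LM}). If it is smooth, the boundary is called \emph{obstruction flat}. Spherical boundaries are obstruction flat, and so are certain non-spherical circle bundles over K\"ahler manifolds (see \cite{EXX}). For bounded domains in $\CC^N$ one may ask whether obstruction flatness forces the boundary to be spherical. Curry and Ebenfelt \cite{CE} pose this problem for $N=2$ and prove rigidity theorems. We show that \emph{the answer is negative for every $N\geq6$} (Theorem~\ref{domain}). We know of no earlier example of this kind.

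The relation between parallel standard tractors and Sasakian Einstein-type structures on an open, dense set is due to Leitner \cite{Le07} and \v Cap and Gover \cite{CG}. The general local theory of holonomy reductions is developed in \cite{CGH}. Our Section~\ref{Sec5} is a variant of these results, and the family (C) is modeled on \cite{AL,Le10}. The work here lies in the analysis of the singular set and in the passage to closed manifolds.

In Sections~\ref{Sec2} and~\ref{Sec3} we recall twistor spinors and tractors. The twistor connection is determined in Section~\ref{Sec4}. Section~\ref{Sec5} treats parallel Hermitian tractors locally. Sections~\ref{Sec6} and~\ref{Sec7} deal with parallel null lines and parallel splittings on closed manifolds. The two classifications are proved in Sections~\ref{Sec8} and~\ref{Sec9}. Finally, in Section~\ref{Sec10} we construct the examples.

\section{Pseudo-Hermitian geometry and twistor spinors}\label{Sec2}

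Throughout, $M^{2m+1}$ is a connected, strictly pseudoconvex CR manifold with $m\geq2$. We assume that $M$ is locally embeddable, which is automatic if $M$ is closed \cite{BdM}. We normalize $d^c$ by $dd^c=i\partial\bar\partial$. The metrics $dd^c\log|w|^2$ on $\CC P^r$ and $-dd^c\log(1-|z|^2)$ on the ball $\CC H^r$ then have Einstein constants $r+1$ and $-(r+1)$.

Let $\theta$ be a pseudo-Hermitian form with Reeb field $T$ and Webster--Tanaka connection $\W$. We use unitary frames $Z_\alpha$ of $T_{10}$, so that $d\theta=ih_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$ with $h_{\alpha\bar\beta}=\delta_{\alpha\beta}$. The index $0$ refers to $T$. We write $A_{\alpha\beta}$ for the torsion, and $R_{\alpha\bar\beta\gamma\bar\delta}$, $R_{\alpha\bar\beta}$, $R$ for the curvature and its traces. The \emph{Schouten tensor} and the \emph{Chern tensor} are
\begin{gather*}
P_{\alpha\bar\beta}=\frac1{m+2}\Big(R_{\alpha\bar\beta}-\frac{R}{2m+2}h_{\alpha\bar\beta}\Big),\\
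S_{\alpha\bar\beta\gamma\bar\delta}=R_{\alpha\bar\beta\gamma\bar\delta}-P_{\alpha\bar\beta}h_{\gamma\bar\delta}-P_{\gamma\bar\beta}h_{\alpha\bar\delta}-P_{\alpha\bar\delta}h_{\gamma\bar\beta}-P_{\gamma\bar\delta}h_{\alpha\bar\beta}.
\end{gather*}
The manifold is spherical exactly if $S=0$. For any function $f>0$ we have $|S|_{\theta/f}=f|S|_\theta$.

We call $\theta$ \emph{Sasakian} if $A=0$. Then $d\theta$ descends to a K\"ahler form on the local leaf spaces of $T$. This is the \emph{transverse metric}, and its curvature is the Webster curvature. Functions annihilated by $T$ are called \emph{basic}.

\begin{Definition}
Let $a\geq1$, $b\geq0$ and $a+b=m+1$. A Sasakian form is \emph{split of type $(a,b)$} if its transverse metric is locally the product of a K\"ahler--Einstein metric of complex dimension $a-1$ with Einstein constant $a$, and one of dimension $b$ with Einstein constant $-(b+1)$.
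\end{Definition}

Equivalently, $P$ is parallel with eigenvalues $\frac12$ and $-\frac12$ of multiplicities $a-1$ and $b$. In this case $S=S^+\oplus S^-$, where $S^+$ and $S^-$ are the differences between the curvature tensors of the two factors and those of $\CC P^{a-1}$ and $\CC H^b$. The case $b=0$ is that of \emph{Sasaki--Einstein} manifolds.

Let $\cE(1)$ be a local $(m+2)$nd root of the anticanonical bundle. Any $\theta$ induces a metric and a connection on its powers $\cE(p)$. Fix $0<q<m$, and put $k=q+1$ and $\ell=m-2q$. The CR twistor operator of weight $\ell$ in \cite{Le21} acts on $\Lambda^qT_{01}^*\otimes E$, where $E$ is locally $\cE(-k)$. We pass to the complex conjugate bundle. By a \emph{twist} we mean a line bundle $\cL$ on $M$ which is locally identified with $\cE(k)$, the identifications differing by constants of modulus one. This covers all ${\rm spin}^\CC$ structures of weight $\ell$, and it does not require a global root.

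\begin{Definition}
A \emph{twistor spinor} of non-extremal weight $\ell$ is a section $\phi\not\equiv0$ of $\Lambda^qT_{10}^*\otimes\cL$, for some twist $\cL$, such that $\W_\beta\phi_{\alpha_1\dots\alpha_q}$ is totally skew and the trace-free part of $\W_{\bar\beta}\phi_{\alpha_1\dots\alpha_q}$ vanishes.
\end{Definition}

The two conditions say that the components of $\W\phi$ in the kernel of Clifford multiplication vanish. This is the equation $\mathcal P_\ell\phi=0$ of \cite{Le21}.

\section{Tractors and CR holonomy}\label{Sec3}

A root $\cE(1)$ determines the \emph{standard tractor bundle} $\cT$ of rank $m+2$. It has a Hermitian metric $h$ of signature $(m+1,1)$, a null line subbundle $\cE(-1)$, and the normal connection $\nabla$ with $\nabla h=0$. We take $h$ linear in the first argument and write $v^*=h(\cdot,v)$. Endomorphisms and subbundles of $\cT$ do not depend on the root, so they make sense globally. We need three standard facts.

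\emph{The connection} (see \cite{CG,GG}; we use the conjugate of the cotractor bundle of \cite{GG}). A form $\theta$ gives a splitting $\cT=\CC X\oplus\cT_0\oplus\CC Y$. Here $X$ is a local unit section of $\cE(-1)$, the tractor $Y$ is null with $h(X,Y)=1$, and $\cT_0=\{X,Y\}^\perp\cong T_{10}\otimes\cE(-1)$ has the unitary frame $e_\alpha=Z_\alpha\otimes X$. In this splitting
\[
\nabla=\W+\Gamma-\frac{i\operatorname{tr}P}{m+2}\,\theta,
\]
where
\begin{equation}\label{conn}
\begin{aligned}
\Gamma_\beta X&=e_\beta,&\Gamma_{\bar\beta}X&=0,&\Gamma_0X&=iY,\\
\Gamma_\beta e_\alpha&=-iA_{\alpha\beta}X,&\Gamma_{\bar\beta}e_\alpha&=-h_{\alpha\bar\beta}Y-P_{\alpha\bar\beta}X,&\Gamma_0e_\alpha&=iP_\alpha{}^\gamma e_\gamma-2iU_\alpha X,\\
\Gamma_\beta Y&=P_\beta{}^\gamma e_\gamma-U_\beta X,&\Gamma_{\bar\beta}Y&=-iA_{\bar\beta}{}^\gamma e_\gamma+U_{\bar\beta}X,&\Gamma_0Y&=-2iU^\gamma e_\gamma-isX.
\end{aligned}
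\end{equation}
About $U_\alpha$ and $s$ we only need to know that $U=0$ and $s=-|P|^2/m$ whenever $A=0$ and $\W P=0$. Note that $\xi\mapsto\nabla_\xi X$ identifies $TM$ with $\{v\colon\operatorname{Re}h(v,X)=0\}/\CC X$.

\emph{The curvature.} The connection $\nabla$ is induced by the Levi-Civita connection of Fefferman's ambient K\"ahler metric, whose Ricci tensor vanishes over $M$ (see \cite{Cap02,Fef}). Hence there are endomorphisms $\cR(u,\bar v)$ of $\cT$, linear in $u\in\cT$ and antilinear in $v\in\cT$, with
\begin{equation}\label{sym}
\cR(u,\bar v)w=\cR(w,\bar v)u,\quad \cR(u,\bar v)^*=\cR(v,\bar u),\quad \operatorname{tr}\cR(u,\bar v)=0,\quad \cR(u,\bar v)X=0,
\end{equation}
such that the curvature of $\nabla$ is
\begin{equation}\label{curv}
F(\xi,\eta)=\cR\big(\nabla_\xi X,\overline{\nabla_\eta X}\big)-\cR\big(\nabla_\eta X,\overline{\nabla_\xi X}\big).
\end{equation}
All traces of $\cR$ vanish, and so does $\cR$ when $X$ is inserted in any slot. The tensor induced by $\cR$ on $X^\perp/\CC X$ is the Chern tensor.

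\emph{Symmetries} (see \cite[Corollary~3.5]{Cap08}). Let $B$ be a parallel, skew-Hermitian endomorphism of $\cT$. The condition
\[
\nabla_{\xi_B}X\equiv BX\mod X
\]
defines a CR vector field $\xi_B$, whose adjoint tractor is the trace-free part of $B$. The map $B\mapsto\xi_B$ preserves brackets up to sign. If $\xi_B(p)=0$, then the flow of $\xi_B$ acts on $\mathbb P(\cT_p)$ by $\exp(tB)$. A CR automorphism which fixes $p$ and acts trivially on $\mathbb P(\cT_p)$ is the identity.

The \emph{CR holonomy} $G\subset{\rm PU}(m+1,1)$ is the holonomy group of $\nabla$ on $\mathbb P(\cT)$. Its identity component $G_0$ is trivial exactly if $M$ is spherical. We call the holonomy \emph{special} if $G\neq{\rm PU}(m+1,1)$. A subspace of signature $(b,1)$, $b\geq0$, is called \emph{Lorentzian}.

\section{The twistor connection}\label{Sec4}

Let $0<q<m$ and $k=q+1$. The bundle $\mathcal W=\Lambda^k\cT^*\otimes\cE(-k)\otimes\cL$ is globally defined. Locally it is $\Lambda^k\cT^*$, so it carries the connection $\nabla$. A section $\Psi$ of $\mathcal W$ has the \emph{primary part}
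\[
\phi_{\alpha_1\dots\alpha_q}=\Psi(X,e_{\alpha_1},\dots,e_{\alpha_q}),
\]
which is a section of $\Lambda^qT_{10}^*\otimes\cL$. By \eqref{conn}, the primary part of $\nabla_\beta\Psi$ differs from $\W_\beta\phi$ by a totally skew term. That of $\nabla_{\bar\beta}\Psi$ differs from $\W_{\bar\beta}\phi$ by a pure trace. Hence the primary part of a parallel $\Psi$ solves the twistor equation. The converse holds as well.

\begin{Theorem}\label{prolong}
The map $\Psi\mapsto\phi$ is an isomorphism from the parallel sections of $\mathcal W$ onto the solutions of the twistor equation. In particular, the solution space has dimension at most $\binom{m+2}{q+1}$, and equality forces $M$ to be spherical.
\end{Theorem}

\begin{proof}
We use the BGG construction \cite{CD,CSS}. Let $\partial^*$ be the Kostant codifferential on $\mathcal W$-valued forms. Every $\phi$ is the primary part of a unique $\Psi$ with $\partial^*\nabla\Psi=0$. The first BGG operator maps $\phi$ to the class of $\nabla\Psi$ in $\ker\partial^*/\operatorname{im}\partial^*$. Since $2\leq k\leq m$, the highest weight of $\Lambda^k$ is orthogonal to both crossed simple roots. By Kostant's theorem this quotient is then the sum of the Cartan products of $\Lambda^qT_{10}^*\otimes\cL$ with $T_{10}^*$ and with $T_{01}^*$. So the first BGG operator is the twistor operator.

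If $\phi$ is a solution, $\nabla\Psi$ is therefore a section of $\operatorname{im}\partial^*$. On such sections $\partial^*d^\nabla$ is injective. As $d^\nabla\nabla\Psi=F\cdot\Psi$, it suffices to show that $\partial^*(F\cdot\Psi)=0$ for every $\Psi$ (cf.\ \cite{HSSS}).

A covector $\xi\mapsto\operatorname{Re}h(\nabla_\xi X,v)$, $v\in X^\perp$, acts on $\cT$ by a fixed multiple of $K_v=Xv^*-vX^*$. The value of $\partial^*(F\cdot\Psi)$ on a vector $\eta$ is a linear combination of
\[
\theta(\eta)\sum_\alpha F(Z_\alpha,Z_{\bar\alpha})\cdot\Psi\qquad\text{and}\qquad\sum_jK_{v_j}\cdot F(\xi_j,\eta)\cdot\Psi,
\]
where $\xi_j$ is a basis of $TM$ and the $v_j$ represent the dual basis. The first term vanishes, since $\sum_\alpha\cR(e_\alpha,\bar e_\alpha)=-\cR(X,\bar Y)-\cR(Y,\bar X)=0$.

In the second term, the pairs $(\nabla_{\xi_j}X,v_j)$ can be taken to be $(e_\alpha,e_\alpha)$, $(ie_\alpha,ie_\alpha)$ and $(iY,iX)$. We may add the pairs $(Y,X)$, $(X,Y)$ and $(iX,iY)$, because $K_X=0$ and $\cR$ annihilates $X$. This gives a trace over all of $\cT$. Let $\varepsilon_A$ be an orthonormal basis of $\cT$ with signs $s_A$, and put $u=\nabla_\eta X$. By \eqref{curv}, the second term is $-2$ times
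\[
\sum_As_A\,\varepsilon_A^*\wedge\iota_X\big(\cR(\varepsilon_A,\bar u)\cdot\Psi\big)+X^*\wedge\sum_As_A\,\iota_{\varepsilon_A}\big(\cR(u,\bar\varepsilon_A)\cdot\Psi\big).
\]
In the first sum $\iota_X$ commutes with $\cR$. What remains is an alternation of $(w,w')\mapsto\cR(w,\bar u)w'$, and this map is symmetric. In the second sum one contribution is a trace of $\cR$. In the others the symmetric tensor $\sum_As_A\,\varepsilon_A\otimes\cR(u,\bar\varepsilon_A)w$ is inserted into the form $\Psi$. Thus both sums vanish.

If the dimension is maximal, the trace-free $F$ acts trivially on $\Lambda^k\cT^*$. Hence $F=0$.
\end{proof}

Conversely, let $\mathcal F\subset\Lambda^k\cT^*$ be a parallel line subbundle on which $\nabla$ is flat and preserves a definite metric. Then $\cL=\cE(k)\otimes\mathcal F^{-1}$ is a twist, and $\mathcal F$ defines a twistor spinor.

\section{Parallel Hermitian tractors and Sasakian structures}\label{Sec5}

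Let $Q$ be a parallel Hermitian endomorphism of $\cT$. We write $Q(u,v)=h(Qu,v)$ and $f=Q(X,X)$. The function $f$ rescales like $\theta$. So
\[
\theta_Q:=\theta/f
\]
is a pseudo-Hermitian form on $\{f>0\}$ which does not depend on $\theta$.

\begin{Lemma}\label{sas}
The form $\theta_Q$ is Sasakian with Reeb field $\xi_{iQ}$. In its splitting we have $QX=Y+cX$ for a real function $c$, and $Q(e_\alpha,e_\beta)=P_{\alpha\bar\beta}+c\,h_{\alpha\bar\beta}$.
\end{Lemma}

\begin{proof}
Differentiating $Q(X,X)=1$ with \eqref{conn} gives $Q(e_\alpha,X)=0$. Differentiating this along $Z_\beta$ gives $A_{\alpha\beta}=0$. Differentiating it along $Z_{\bar\beta}$ gives $Q(e_\alpha,e_\beta)=P_{\alpha\bar\beta}+Q(Y,X)h_{\alpha\bar\beta}$. In particular $c=Q(Y,X)$ is real. Finally, $\nabla_TX\equiv iY\equiv iQX$ modulo $X$.
\end{proof}

\begin{Proposition}\label{local}
\begin{enumerate}\itemsep0pt
\item[$(a)$] Let $Q$ be the orthogonal projection onto a parallel, positive definite subbundle $V$ of rank $a\geq1$. Then $\theta_Q$ is split of type $(a,m+1-a)$. If $\cT_0^\pm$ are the eigenspaces of $P$ to $\pm\frac12$, then
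\begin{equation}\label{V}
V=\CC\big(Y+\tfrac12X\big)\oplus\cT_0^+.
\end{equation}
The curvature $F$ annihilates $X$ and $Y$, and it acts on $\cT_0$ as the Chern tensor. Conversely, for any split Sasakian form the subbundle \eqref{V} is parallel.
\item[$(b)$] Let $Q=\nu\nu^*$ with $\nu$ null. Then the transverse metric of $\theta_Q$ is Ricci-flat and $Q=YY^*$. Conversely, $YY^*$ is parallel for any Sasakian form with Ricci-flat transverse metric.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) We have $1=h(QX,X)=h(QX,QX)=2c$. So $Q$ preserves the plane spanned by $X$ and $QX=Y+\frac12X$, and hence also $\cT_0$. By Lemma~\ref{sas}, $P+\frac12$ is an orthogonal projection and \eqref{V} holds. Differentiating $Q(e_\alpha,e_\beta)$ horizontally shows that $P$ is horizontally parallel. It is also invariant under the Reeb flow. Thus $\theta_Q$ is split.

The curvature annihilates $X$ and commutes with $Q$, so it annihilates $Y$. For $u,v\in\cT_0$ we get $\cR(Y,\bar v)u=\cR(u,\bar v)Y=0$. By \eqref{curv} only the Chern tensor contributes to $F$. The converse follows from \eqref{conn} with $U=0$ and $s=-\frac14$.

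(b) Here $QX$ is a null multiple of $\nu$. So $c=0$ and $Q=YY^*$, and Lemma~\ref{sas} gives $P=0$. Conversely, if $A=0$ and $P=0$, then $\Gamma Y=0$.
\end{proof}

Consider the Sasaki--Einstein case, in which $W=V^\perp$ is the line spanned by $Y-\frac12X$. The section $\sigma=(Y+\frac12X)\otimes(Y-\frac12X)^{-1}$ of $V\otimes W^{-1}$ satisfies $\nabla_\beta\sigma=e_\beta\otimes(Y-\frac12X)^{-1}$, $\nabla_{\bar\beta}\sigma=0$ and $\nabla_0\sigma=i\sigma$. Hence $\nabla(r\sigma)$ identifies the tangent bundle of the K\"ahler cone $\RR_+\times M$ with $V\otimes W^{-1}$, and $\nabla$ with the Levi-Civita connection. So, as is well known, $G\subset{\rm U}(m+1)$ is then the holonomy group of the cone.

\section{Parallel null lines}\label{Sec6}

A parallel null line $\mathcal N\subset\cT$ gives rise to Ricci-flat transverse metrics only locally and only up to scale. The Hopf manifold $S^1\times S^{2m}$ shows that the scale can have monodromy. We prove that this is a spherical phenomenon. Part (a) below follows an idea of Webster \cite{Web} on fixed points of CR flows. Part (b) is in the spirit of Gauduchon's work on Einstein--Weyl structures \cite{Gau}.

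\begin{Proposition}\label{null}
Let $M$ be closed with a parallel null line $\mathcal N\subset\cT$, and let $Z$ be the set of points where $X\in\mathcal N$.
\begin{enumerate}\itemsep0pt
\item[$(a)$] If $Z\neq\varnothing$, then $M$ is spherical. If, in addition, $\mathcal N$ is the image of a globally defined, parallel $Q=\nu\nu^*$, then $M$ is the standard sphere.
\item[$(b)$] If $M$ is not spherical, then it has a Sasakian form with Ricci-flat transverse metric.
\end{enumerate}
\end{Proposition}

\begin{proof}
The set $Z$ has no interior points, by \eqref{conn}. Off $Z$ we have $h(X,\mathcal N)\neq0$. Since $F$ is skew-Hermitian and annihilates $X$, it acts trivially on $\mathcal N$. So $\mathcal N$ has local parallel sections $\nu$. Put $\sigma=h(X,\nu)$. By Proposition~\ref{local}, the local forms $\theta_0=\theta/|\sigma|^2$ on $M\setminus Z$ are Sasakian and transversally Ricci-flat. They are unique up to constant factors, and their transverse metrics are real analytic.

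(a) Near $p\in Z$ write $\nu=\bar\sigma Y+\tau^\alpha e_\alpha+\lambda X$ with $\lambda(p)=1$. At $p$ the equation $\nabla\nu=0$ gives $d\tau^\alpha=-\theta^\alpha$ and $d\sigma=i\theta$. So $(\tau,\operatorname{Im}\sigma)$ are coordinates centered at $p$. As $\nu$ is null, $|\tau|^2\leq2|\sigma\lambda|$. Therefore $p$ is isolated in $Z$, and the sets $\{|\sigma|<\epsilon\}$ shrink to $p$. The Reeb field of $\theta_0$ is
\[
\xi=\xi_{i\nu\nu^*}=|\sigma|^2T+2\operatorname{Re}(i\sigma\tau^\alpha Z_\alpha)=O\big(|\sigma|^{3/2}\big).
\]
We have $\nabla_\xi X=i\sigma\nu+cX$ with $c=-i\sigma\lambda+O(|\xi|)$. Hence $\xi(\sigma)=h(\nabla_\xi X,\nu)=c\sigma$, and
\[
\xi(1/\sigma)=i+o(1)\qquad\text{at }p.
\]
Along an orbit starting close to $p$ we thus have $|1/\sigma(t)|\geq\frac12(|1/\sigma(0)|+|t|)$ in one of the two time directions. In this direction the orbit stays close to $p$ and converges to $p$. The function $|S|_{\theta_0}=|\sigma|^2|S|_\theta$ is constant along the orbit, so it vanishes. Thus $S=0$ near $p$. Since $M\setminus Z$ is connected, analyticity gives $S\equiv0$.

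If $Q$ is global, then $\xi$ is a non-trivial CR vector field on $M$ whose $1$-jet at $p$ vanishes. Its flow is not contained in a compact group. By Schoen's theorem \cite{Sch}, a closed, strictly pseudoconvex CR manifold with non-compact automorphism group is the standard sphere.

(b) By (a), $Z$ is empty. So $\theta_0$ is defined on the universal cover $\widetilde M$, and $\gamma^*\theta_0=\chi(\gamma)\theta_0$ for a character $\chi\colon\pi_1(M)\to\RR_+$. We have to show that $\chi=1$. A function $u$ on $\widetilde M$ has \emph{weight} $r$ if $u\circ\gamma=\chi(\gamma)^ru$ for all $\gamma$. All geometric data below refer to $\theta_0$.

The function $|(\W)^jS|^2$ is basic of weight $-(j+2)$. By analyticity and compactness, there is a $J$ such that these functions for $j\leq J$ have no common zero. With $n=(J+2)!$ the function
\[
v=\Big(\sum_{j\leq J}|(\W)^jS|^{2n/(j+2)}\Big)^{-1/n}
\]
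is smooth, positive, basic and of weight $1$. The field $vT$ descends to $M$ and $v$ is constant along its orbits. So the Reeb flow $\Phi_t$ is complete. Each deck transformation conjugates it to a linear reparametrization of itself.

Let $\Delta_b$ be the sub-Laplacian. The H\"ormander operator $v\Delta_b$ descends to $M$ and annihilates the constants. Hence it has a smooth, positive invariant density. We write this density as $uv^{-1}\theta_0\wedge d\theta_0^m$. Then $u>0$ has weight $-m$ and $\Delta_bu=0$. Since $uv^m$ is bounded above and below,
\[
u_*=\sup_{t\in\RR}u\circ\Phi_t
\]
is finite, positive, basic and of weight $-m$. As the supremum of a locally bounded family of harmonic functions, it is continuous with $\Delta_bu_*\geq0$ in the sense of distributions. The measure $(\Delta_bu_*)\,\theta_0\wedge d\theta_0^m$ descends to $M$, where it is a divergence. So it vanishes, and $u_*$ is smooth and harmonic for the transverse metric.

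Put $y=u_*^{-1/(2m)}$. For the transverse metric, of real dimension $2m$, we have $\Delta y=(2m+1)|\nabla y|^2/y$. The function $|\nabla y|^2$ has weight $0$, so it attains its maximum. At a maximum point the Bochner formula gives
\[
0\geq|\nabla^2y|^2+\langle\nabla y,\nabla\Delta y\rangle\geq\Big(\frac{(2m+1)^2}{2m}-(2m+1)\Big)\frac{|\nabla y|^4}{y^2}.
\]
Hence $u_*$ is constant. It has weight $-m$, so $\chi=1$.
\end{proof}

\section{Collapsing sphere bundles}\label{Sec7}

Let $a,b\geq1$ and $a+b=m+1$. Let $\overline\Omega$ be a compact, connected complex orbifold of dimension $b$, with non-empty, strictly pseudoconvex boundary and no singular points on the boundary. We assume that the following data are given.
\begin{itemize}\itemsep0pt
\item A K\"ahler--Einstein metric $\omega$ with Einstein constant $-(b+1)$ on the interior $\Omega$.
\item A holomorphic orbibundle $\cV\to\overline\Omega$ of rank $a$ with a Hermitian metric over $\Omega$. The isotropy groups act freely on the unit spheres of the fibers.
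\item Local holomorphic frames of $\cV$ in which the metric is $|w|^2/\rho$, where $\omega=-dd^c\log\rho$. At boundary points the frames are smooth up to the boundary and $\rho$ is a smooth defining function.
\end{itemize}
Thus $\omega$ is complete, with a potential that has no logarithmic terms at the boundary.

\begin{Definition}
The hypersurface $M(\Omega,\cV)\subset\cV$ with the local equation $|w|^2=\rho$ is called a \emph{collapsing sphere bundle} of type $(a,b)$.
\end{Definition}

This is a closed manifold. It consists of the unit sphere bundle over $\Omega$ and of a copy of $\partial\Omega$ in the zero section. Along $\partial\Omega$ its Levi form is the sum of $|dw|^2$ and the Levi form of $\partial\Omega$. On the sphere bundle we have the pseudo-Hermitian form $d^c\log(|w|^2/\rho)$. It is Sasakian, and its transverse metric is locally that of $\CC P^{a-1}\times\Omega$. So $M(\Omega,\cV)$ is strictly pseudoconvex, and it is spherical exactly if $\omega$ is locally complex hyperbolic.

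By Proposition~\ref{local} there is a parallel projection $Q$ of rank $a$ on the complement of $\partial\Omega$. Since $\partial\Omega$ has codimension $2a\geq2$, generic segments avoid it. So $Q$ is locally Lipschitz and extends to a parallel projection on $M(\Omega,\cV)$. The function $f$ vanishes exactly on $\partial\Omega$. We now prove the converse.

\begin{Theorem}\label{split}
Let $M$ be closed with a parallel orthogonal splitting $\cT=V\oplus W$, where $V$ is positive definite of rank $a\geq1$. Let $Z$ be the set where $X\in W$. If $Z=\varnothing$, then $M$ has a split Sasakian form of type $(a,m+1-a)$. Otherwise $M$ is a collapsing sphere bundle of this type, and $Z=\partial\Omega$.
\end{Theorem}

\begin{proof}
Let $Q$ be the projection onto $V$, and put $X_V=QX$. Then $f=|X_V|^2$ vanishes exactly on $Z$. The first case is Proposition~\ref{local}. Let $Z\neq\varnothing$, which forces $b=m+1-a\geq1$. Along $Z$ we have $V\subset X^\perp$, so $\nabla X_V$ maps the Levi distribution onto $V$. Hence $Z$ is a submanifold of codimension $2a$. Its complement $M^\circ$ is connected and carries the split form $\theta_Q$.

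\emph{Step 1: $V$ is flat.} Fix a form $\theta$ on $M$. Near a point of $Z$ choose a section $u$ of $W$ with $h(u,X)=1$. Since $h(-X_V+fu,X)=0$, there is a vector field $\eta$ with
\[
\nabla_\eta X=-X_V+fu+cX.
\]
Both $\eta$ and $c$ are $O(f^{1/2})$. Projecting to $V$ gives $\nabla_\eta X_V=(c-1)X_V$, so $\eta(f)=(-2+O(f^{1/2}))f$. Therefore the orbits which start close to the given point converge to $Z$.

On $M^\circ$, in the splitting of $\theta_Q$, the $\cT_0^+$-component of $\eta$ is $\nabla_\eta X_V$ modulo $X_V$, and so it vanishes. Since the transverse metric is a product, $|S^+|_{\theta_Q}$ is constant along the orbits. It is bounded by $|S|_{\theta_Q}=f|S|_\theta$, which tends to $0$. Thus $S^+=0$ on an open set, and by analyticity on all of $M^\circ$. By Proposition~\ref{local}, $F$ vanishes on $V$.

\emph{Step 2: an action of ${\rm U}(a)$.} On the universal cover $\widetilde M$, the parallel skew-Hermitian endomorphisms $B$ of $V$, extended by zero on $W$, form the Lie algebra $\mathfrak u(a)$. The fields $\xi_B$ are bounded for a metric lifted from $M$, hence complete. They vanish on the preimage $\widetilde Z$ of $Z$. So the universal covering group of ${\rm U}(a)$ acts on $\widetilde M$ by CR automorphisms. An element of the kernel of the covering fixes each $p\in\widetilde Z$ and acts trivially on $\mathbb P(\cT_p)$. So it acts as the identity, and we have an action of ${\rm U}(a)$. The deck transformations normalize this action, and each acts on ${\rm U}(a)$ by an inner automorphism.

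\emph{Step 3: the interior.} The flat bundle $\mathbb P(V)$ is trivial on $\widetilde M$. So $[X_V]$ is an equivariant CR map from $\widetilde M\setminus\widetilde Z$ onto $\CC P^{a-1}$. Its differential is an isomorphism on $\cT_0^+$, and it annihilates $\cT_0^-$ and the Reeb field. Let $M_1$ be the fiber over $[1:0:\dots:0]$. It is a Sasakian manifold whose transverse metric is the negative factor.

The subgroup ${\rm U}(a-1)$ annihilates $X_V$ along $M_1$, so it fixes $M_1$ pointwise. The complementary ${\rm U}(1)$ acts on $M_1$ by the Reeb flow, since there $BX=iQX$. Hence $\widetilde\Omega=M_1/{\rm U}(1)$ is a K\"ahler--Einstein orbifold with Einstein constant $-(b+1)$. Moreover, $M_1$ is the unit circle bundle of a holomorphic line orbibundle $\Lambda$ with curvature form $-\omega$. The action gives a diffeomorphism
\[
M_1\times_{{\rm U}(1)}S^{2a-1}\longrightarrow\widetilde M\setminus\widetilde Z,
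\]
and the left side is the unit sphere bundle of $\Lambda\otimes\CC^a$. Along $M_1$ the differential maps the complex tangent spaces of the two factors complex linearly onto $\cT_0^-$ and $\cT_0^+$. By equivariance the map is a CR isomorphism.

\emph{Step 4: the boundary.} Let $p\in\widetilde Z$. The group ${\rm U}(a)$ acts on $T_p\widetilde M=T_p\widetilde Z\oplus V_p$, trivially on the first summand and in the standard way on the second. Averaging a local embedding over the group, we obtain an equivariant CR embedding $(z,w)$ of a neighborhood of $p$ into $\CC^b\times\CC^a$. Its image is a graph
\[
\operatorname{Im}z_b=\varphi\big(z_1,\dots,z_{b-1},\operatorname{Re}z_b,|w|^2\big).
\]
By Whitney's theorem on even functions, $\varphi$ is smooth in all its arguments. The Levi form is non-degenerate, so the derivative of $\varphi$ in $|w|^2$ is non-zero. The image is therefore given by $|w|^2=\rho(z)$, with $\rho$ smooth and $d\rho\neq0$. The hypersurface $\{\rho=0\}$ corresponds to $\widetilde Z$, and it is strictly pseudoconvex.

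In this chart $M_1$ is given by $|w_1|^2=\rho>0$ and $w_2=\dots=w_a=0$. Thus $z$ is a holomorphic chart of $\widetilde\Omega$, and $w_1$ is a fiber coordinate of $\Lambda$ in which the metric is $|w_1|^2/\rho$. In particular $\omega=-dd^c\log\rho$. Two such charts are related by $z'=z'(z)$ and $w'=\lambda(z)w$. By Whitney's theorem again, $z'$ and $\lambda$ are smooth up to $\{\rho=0\}$. So $\widetilde M/{\rm U}(a)=\widetilde\Omega\cup\widetilde Z$ is a complex orbifold with boundary, over which $\Lambda$ extends.

Finally, a deck transformation composed with a suitable element of ${\rm U}(a)$ commutes with ${\rm U}(a)$, and so it preserves $M_1$. Hence the deck group acts by unitary holomorphic automorphisms of $\Lambda\otimes\CC^a$. Its action on $\widetilde M/{\rm U}(a)$ is proper and cocompact, and it is free along $\widetilde Z$. The quotients are the required $\overline\Omega$ and $\cV$.
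\end{proof}

\section{Closed CR manifolds with special holonomy}\label{Sec8}

It remains to exclude irreducible special holonomy. Di Scala and Leistner \cite{DL} have classified the connected Lie subgroups of ${\rm SO}(2,n)$ which act irreducibly on $\RR^{2,n}$. By their list, an irreducible connected subgroup of ${\rm U}(m+1,1)$ which contains the center is either ${\rm U}(m+1,1)$ or conjugate to ${\rm U}(1)\cdot{\rm SO}_0(m+1,1)$.

\begin{Lemma}\label{red}
If $M$ is not spherical and $G$ is special, then $G$ preserves a null line or a proper Lorentzian subspace.
\end{Lemma}

\begin{proof}
Suppose first that $G_0$ acts irreducibly. Its Lie algebra is then $\mathfrak{so}(m+1,1)$. So at each point the curvature is skew with respect to a symmetric form $\beta(u,v)=h(u,jv)$, where $j$ is a real structure which preserves the null cone. For $u,v\in X^\perp$ the endomorphism $\cR(u,\bar v)$ is a complex combination of values of $F$. Hence, for $w,y\in X^\perp$, the expression $\beta(\cR(u,\bar v)w,y)$ is skew in $w,y$. By \eqref{sym} it is symmetric in $u,w$. So it vanishes, and
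\[
\cR(u,\bar v)w\in\CC\,jX\cap X^\perp\subset\CC X.
\]
This means that $S=0$, a contradiction.

So the non-trivial normal subgroup $G_0$ acts reducibly. Consider its action on the closed ball $\overline{\CC H^{m+1}}$. If it fixes an interior point, its fixed set is a proper complex subspace, and this is $G$-invariant. If it fixes only boundary points, there are at most two of them, because three boundary points have compact stabilizer. Then $G$ preserves a null line or a Lorentzian plane. Otherwise $G_0$ preserves a proper $\CC H^b$ and has unbounded orbits. Its limit set is non-empty, $G$-invariant and contained in $\partial\CC H^b$. The span of this set is a $G$-invariant null line or proper Lorentzian subspace.
\end{proof}

\begin{Theorem}\label{holonomy}
Let $M^{2m+1}$, $m\geq2$, be a closed, connected, strictly pseudoconvex CR manifold which is not spherical. The CR holonomy of $M$ is special if and only if one of the following holds.
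\begin{enumerate}\itemsep0pt
\item[$({\rm A})$] $M$ has a Sasakian form with Ricci-flat transverse metric.
\item[$({\rm B})$] $M$ has a split Sasakian form of type $(a,b)$, with $a\geq1$ and $b\geq0$.
\item[$({\rm C})$] $M$ is a collapsing sphere bundle of type $(a,b)$, with $a\geq1$ and $b\geq2$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $G$ be special. By Lemma~\ref{red} there is a parallel null line or a proper parallel Lorentzian subbundle. In the first case Proposition~\ref{null} gives (A). In the second case Theorem~\ref{split} gives (B) or (C). Collapsing sphere bundles with $b=1$ are spherical. Conversely, in each of the three cases we have found a parallel endomorphism of $\cT$ which is not a scalar.
\end{proof}

\section{Closed CR manifolds with twistor spinors}\label{Sec9}

To a form $\Psi$ on a Hermitian vector space we assign the Hermitian endomorphism $Q_\Psi$ with
\[
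Q_\Psi(u,v)=\langle\iota_u\Psi,\iota_v\Psi\rangle.
\]
For the tractor form of a twistor spinor $\phi$, this is the analogue of the Dirac current. It is globally defined and parallel, and $Q_\Psi(X,X)=|\phi|^2$.

\begin{Lemma}\label{linalg}
Let $n\geq2$ and $1\leq j\leq n$. Suppose that a subgroup of ${\rm U}(n,1)$ preserves a $j$-form $\Psi\neq0$ up to phase. Then it preserves a proper Lorentzian subspace, or it preserves $\nu\nu^*$ for some null vector $\nu\neq0$.
\end{Lemma}

\begin{proof}
For null $u$, the number $Q_\Psi(u,u)$ is the squared norm of the form induced by $\iota_u\Psi$ on the definite space $u^\perp/\CC u$. The forms for which it vanishes for all null $u$ make up a proper submodule of the irreducible module of $j$-forms. So this submodule is zero, and $Q_\Psi$ is not a scalar.

The generalized eigenspaces of $Q_\Psi$, for real eigenvalues and for conjugate pairs, give an invariant orthogonal decomposition. A conjugate pair contributes only two dimensions. So we find a proper Lorentzian summand, unless $Q_\Psi$ has a single, real eigenvalue $c$. In that case the last non-zero power of $Q_\Psi-c$ is Hermitian with totally null image. Hence it equals $\pm\nu\nu^*$.
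\end{proof}

\begin{Theorem}\label{twistor}
A closed, connected, strictly pseudoconvex CR manifold $M^{2m+1}$, $m\geq2$, carries a twistor spinor of non-extremal weight if and only if one of the following holds.
\begin{enumerate}\itemsep0pt
\item[$1.$] $M=S^{2m+1}/\Gamma$, where $\Gamma\subset{\rm U}(m+1)$ preserves a line in $\Lambda^j(\CC^{m+1})^*$ for some $1\leq j\leq m$.
\item[$2.$] $M$ has a Sasaki--Einstein form whose lift to the universal cover belongs to a non-spherical $3$-Sasakian structure.
\item[$3.$] $M$ has a Sasakian form with Ricci-flat transverse metric and with a $\W$-parallel spinor of non-extremal weight.
\item[$4.$] $M$ has a split Sasakian form of type $(a,b)$ with $2\leq a\leq m$.
\item[$5.$] $M$ is a collapsing sphere bundle of type $(a,b)$ with $2\leq a\leq m$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\phi$ be a twistor spinor and $\Psi$ its parallel $k$-form, $2\leq k\leq m$. We apply Lemma~\ref{linalg} to the holonomy.

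Suppose that there is a parallel $\nu\nu^*$. By Propositions~\ref{null} and~\ref{local}, either $M$ is the sphere, which is case~1, or $\theta_{\nu\nu^*}$ is globally defined with $A=0$ and $P=0$. In the latter case consider the components $\zeta=\Psi(Y,e,\dots,e)$, $\psi=\Psi(e,\dots,e)$ and $\chi=\Psi(X,Y,e,\dots,e)$. By \eqref{conn}, $\W\zeta=0$ and $\W_0\phi=i\zeta$. Integrating $T\langle\phi,\zeta\rangle=i|\zeta|^2$ over $M$ gives $\zeta=0$. Then $\psi$ and $\chi$ are parallel. The horizontal derivative of $\phi$ is a linear expression in $\psi$ and $\chi$ with constant coefficients, so it is parallel too. Integration by parts shows that it vanishes. This is case~3.

Suppose that there is no parallel $\nu\nu^*$. Choose a parallel Lorentzian subbundle $W$ of minimal rank $b+1$. By Lemma~\ref{linalg}, $b\leq m$. Put $V=W^\perp$. If $1\leq b\leq m-1$, then Theorem~\ref{split} gives case~4 or~5.

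If $b=m$ or $b=0$, one of the summands is a line. The components of $\Psi$ are then forms of degrees $k$ and $k-1$ on the other summand. So this summand carries a non-zero form of some degree $j\in\{1,\dots,m\}$ which is invariant up to phase. For $b=m$, Lemma~\ref{linalg} applied to $W$ contradicts our choices. For $b=0$, the manifold is Sasaki--Einstein and the holonomy of its cone preserves a line of $(j,0)$-forms. By Gallot's theorem \cite{Gal} the cone is flat or locally irreducible. If it is flat, we are in case~1. Otherwise, by Berger's theorem, its restricted holonomy is ${\rm SU}(m+1)$ or ${\rm Sp}(\frac{m+1}2)$. The first group preserves no such line, and the second gives case~2.

For the converse, we use the remark after Theorem~\ref{prolong}. In case~1 we take the given line of forms on $V$, multiplied by $W^*$ if $j=1$. In case~2 we take the line of the holomorphic symplectic form, which is preserved by the normalizer of ${\rm Sp}(\frac{m+1}2)$. In case~3 the parallel spinor is a twistor spinor. In cases~4 and~5 we take $\Lambda^aV^*$. This line is flat by Proposition~\ref{local}, since $S^+$ is trace-free.
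\end{proof}

For $m=2$ case~2 cannot occur. In case~3 the transverse metric is a Ricci-flat K\"ahler surface with a local parallel $1$-form, so it is flat. In cases~4 and~5 both transverse factors are curves. Thus closed $5$-manifolds with twistor spinors of non-extremal weight are spherical.

We can also describe the zeros.

\begin{Corollary}\label{zeros}
Let $\phi$ be a twistor spinor of non-extremal weight on a closed manifold $M$.
\begin{enumerate}\itemsep0pt
\item[$(a)$] If $\phi$ has no zeros, then $\theta/|\phi|^2$ is Sasakian.
\item[$(b)$] If $\phi$ has a zero, then either $M$ is the standard sphere and the zero is unique, or $M$ is a collapsing sphere bundle and the zero set of $\phi$ is $\partial\Omega$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Part (a) is Lemma~\ref{sas} for $Q_\Psi$. For (b), note that $Q_\Psi$ is non-negative on the null cone. By Finsler's lemma, the form $Q'=Q_\Psi-c\,h$ is positive semidefinite for some constant $c$. Its kernel $K$ is a proper parallel subbundle, and $\phi$ vanishes exactly where $X\in K$. Since $K$ contains a null vector, it is Lorentzian or degenerate.

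If $K$ is Lorentzian, we apply Theorem~\ref{split} with $W=K$. If $K$ is degenerate, its only null line is its radical. The generalized $0$-eigenspace of $Q'$ is non-degenerate, so it is larger than $K$. The last non-zero power of $Q'$ on it is $\pm\nu\nu^*$, where $\nu$ spans the radical. Now Proposition~\ref{null}(a) applies.
\end{proof}

\section{Examples of collapsing sphere bundles}\label{Sec10}

\subsection{Twistor spinors with zeros}

We use Calabi's ansatz \cite{Cal} on the line bundle $\mathcal O(-d)\to\CC P^{b-1}$, with $b\geq2$ and $d=2b+1$. Let $t$ be the logarithm of the squared fiber norm, and let $\omega=dd^cu(t)$, $y=u'$ and $\Theta=u''$. The metric has Einstein constant $-(b+1)$ if
\begin{equation}\label{calabi}
y^{b-1}\Theta=\exp\big((b+1)u+bt/d\big).
\end{equation}
After adding a constant to $u$, this is solved by
\[
\Theta=y^2+\frac yd-Cy^{1-b},\qquad t=-\int_y^\infty\frac{dy}\Theta,\qquad y>\frac1d,
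\]
where $C$ is chosen such that $\Theta=0$ at $y=1/d$. At this point $d\Theta/dy=1$, so $\omega$ extends smoothly over the zero section. We obtain a K\"ahler--Einstein metric on the disc bundle $\Omega=\{t<0\}$. For $x=1/y$ we have $dt/dx=-(1+x/d-Cx^{b+1})^{-1}$. So $x$ is a smooth defining function of $\Omega$, and by \eqref{calabi} so is $e^{-u}$.

\begin{Example}
The canonical bundle of $\Omega$ is the pullback of $\mathcal O(b+1)$. So the pullback $\Lambda$ of $\mathcal O(-1)$ is a $(b+1)$st root of the anticanonical bundle, and it inherits a metric from $\omega$. The bundle $\cV=\Lambda\otimes\CC^a$ satisfies the conditions of Section~\ref{Sec7}. The manifold $M(\Omega,\cV)$ is not spherical, since $\Omega$ contains a rational curve. For $a\geq2$ it is simply connected. Moreover, $\Lambda$ is a global root $\cE(1)$. Hence $V$ is trivial as a flat bundle.

Take $b=2$ and $a=m-1$, with $m\geq3$. The constant forms in $\Lambda^kV^*$, $2\leq k\leq m-1$, and in $\Lambda^3W^*\wedge\Lambda^{m-3}V^*$ give twistor spinors of \emph{every} non-extremal weight, for the ${\rm spin}^\CC$ structures of \cite{Le21}. Those of the first kind vanish along the lens space $\partial\Omega=S^3/\mathbb Z_5$. So they are not parallel for any pseudo-Hermitian form. For even $m\geq4$ they include twistor spinors of weight $\ell=0$, that is, for the spin structure.
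\end{Example}

\subsection{Obstruction flat domains in $\CC^N$}

Fefferman's operator on $\CC^N$ is
\[
J(r)=(-1)^N\det\begin{pmatrix}r&r_{\bar k}\\ r_j&r_{j\bar k}\end{pmatrix}=r^{N+1}\det\big((-\log r)_{j\bar k}\big).
\]
The \emph{Cheng--Yau solution} of a bounded, strictly pseudoconvex domain is the unique $r>0$ with $J(r)=1$ for which $-dd^c\log r$ is a complete K\"ahler metric. We first construct a Stein manifold whose Cheng--Yau metric has a smooth potential. It is a Grauert tube around $S^5$ of one particular radius.

\begin{Proposition}\label{quadric}
The domain
\[
\Omega=\Big\{z\in\CC^6\colon\ \sum z_j^2=1,\ \ |z|^4<\tfrac{125}2\Big\}
\]
has a defining function $\rho$, smooth on $\overline\Omega$, such that $-dd^c\log\rho$ is a K\"ahler metric. Moreover, $J(\rho)=1$ in local coordinates whose volume element is the residue form of the quadric.
\end{Proposition}

\begin{proof}
Write $|z|^2=\cosh t$ on the quadric, and consider $\{t<t_0\}$ for any $t_0>0$. The function $u_0=-\log(\cosh t_0-|z|^2)$ is the potential of a complete metric of bounded geometry. By Cheng and Yau \cite[Theorem~4.4]{CY}, there is a unique $u$ with $J(e^{-u})=1$ such that $u-u_0$ is bounded and $dd^cu$ is uniformly equivalent to $dd^cu_0$. By uniqueness, $u$ is ${\rm SO}(6)$-invariant, so it is a function of $t$. With Stenzel's formula \cite{St} for the volume form, the equation reads
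\begin{equation}\label{ode}
(u')^4u''={\rm const}\cdot e^{6u}\sinh^4t.
\end{equation}
The equivalence of the metrics shows that $u'$ and $u''$ are comparable to $(t_0-t)^{-1}$ and $(t_0-t)^{-2}$ near $t_0$. We take $x=1/u'$ as the variable, and put $g=u''/(u')^2$ and $c=\coth t$. Then $x\to0$ at the boundary, $g$ lies between two positive constants, and $dt/dx=-1/g$. The logarithmic derivative of \eqref{ode} gives the system
\begin{equation}\label{system}
x\frac{dg}{dx}=6(g-1)-4xc,\qquad g\frac{dc}{dx}=c^2-1.
\end{equation}

The first equation is solved by
\[
g-1=x^6\Big(C+4\int_x^{x_1}s^{-6}c(s)\,ds\Big).
\]
Here a Taylor monomial $s^i$ of $c$ with $i\neq5$ contributes a polynomial, while $s^5$ contributes a multiple of $x^6\log x$ in addition. Suppose that $c$ is of class $C^j$ up to $x=0$. If $j\leq5$, the Taylor remainder of $c$ contributes a term whose $i$th derivative is $O(x^{j+1-i}|\log x|)$ for $i\leq j$. So $g\in C^j$. If $j\geq6$, the remainder $e$ after degree five contributes $C'x^6-4x\int_0^1\sigma^{-6}e(\sigma x)\,d\sigma$, which is of class $C^j$. So $g\in C^j$, provided that the coefficient of $x^5$ in $c$ vanishes. By the second equation, $g\in C^j$ implies $c\in C^{j+1}$. By induction from $j=0$, we have $c\in C^6$, and both functions are smooth if that coefficient is zero.

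Let $g_j$ and $c_j$ be the Taylor coefficients, and put $D=c_0^2-1$. The first equation of \eqref{system} gives
\[
g_0=1,\qquad g_1=\tfrac45c_0,\qquad g_2=c_1,\qquad g_3=\tfrac43c_2,\qquad g_4=2c_3.
\]
Inserting this into the second equation, we find $c_1=D$ and
\begin{align*}
2c_2&=\tfrac65c_0c_1,&c_2&=\tfrac35c_0D,\\
3c_3&=\tfrac25c_0c_2,&c_3&=\tfrac2{25}c_0^2D,\\
4c_4&=-\tfrac25c_0c_3-\tfrac43c_1c_2,&c_4&=-\tfrac1{125}c_0^3D-\tfrac15c_0D^2,\\
5c_5&=-\tfrac65c_0c_4-3c_1c_3-\tfrac53c_2^2,&c_5&=\tfrac3{3125}\,c_0^2D\,\big(2c_0^2-125D\big).
\end{align*}
Since $c_0=\coth t_0$, we have $c_0^2/D=\cosh^2t_0$. So $c_5=0$ exactly when $\cosh^2t_0=\frac{125}2$.

For this radius $g$ is smooth, and $x$ is a smooth defining function. By \eqref{ode}, $\rho=e^{-u}$ is a constant multiple of $x(\sinh^4t/g)^{1/6}$. So it is a smooth defining function as well.
\end{proof}

The quadric has trivial normal bundle in $\CC^6$. This allows us to embed the collapsing sphere bundles over $\Omega$ as hypersurfaces in Euclidean space.

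\begin{Theorem}\label{domain}
For every $N\geq6$ there is a bounded, strictly pseudoconvex domain in $\CC^N$ with smooth, non-spherical boundary whose Cheng--Yau solution is smooth up to the boundary. The domain is homotopy equivalent to $S^5$, and its boundary has special CR holonomy.
\end{Theorem}

\begin{proof}
Let $\Omega$ and $\rho$ be as in Proposition~\ref{quadric}, and put $a=N-5$. Consider
\[
\mathcal D=\{(z,w)\in\Omega\times\CC^a\colon|w|^2<\rho(z)\}.
\]
This domain retracts onto $\Omega$, and hence onto $S^5$. Its boundary is a collapsing sphere bundle of type $(a,5)$, with trivial $\cV$. The complete, simply connected manifold $\Omega$ is not contractible, so it is not complex hyperbolic. Therefore $\partial\mathcal D$ is not spherical.

The function $r_0=\rho-|w|^2$ is a smooth defining function, and $-\log r_0=-\log\rho-\log(1-|w|^2/\rho)$ is strictly plurisubharmonic. Taking the Schur complement of the $w$-block in the determinant gives the familiar identity for Hartogs domains,
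\[
J(\rho-|w|^2)=J(\rho)=1.
\]

For small $\epsilon>0$ consider
\[
\Phi(z,w)=\big((1+\epsilon w_1)z,\,w_2,\dots,w_a\big)\in\CC^N.
\]
The squares of the first six components add up to $(1+\epsilon w_1)^2$. So $\Phi$ is a biholomorphism from a neighborhood of $\overline{\mathcal D}$ onto an open subset of $\CC^N$. Let $\delta$ be its Jacobian with respect to the product of the residue form and $dw_1\wedge\dots\wedge dw_a$. This is a holomorphic function without zeros. Then
\[
r=\big(|\delta|^{2/(N+1)}r_0\big)\circ\Phi^{-1}
\]
is a smooth defining function of $\Phi(\mathcal D)$ with $J(r)=1$, and $-dd^c\log r$ is a complete K\"ahler metric. So $r$ is the Cheng--Yau solution.
\end{proof}

\begin{Remark}
For $N\geq7$ the boundaries in Theorem~\ref{domain} carry twistor spinors of non-extremal weight, by Theorem~\ref{twistor}. Our construction says nothing about domains with $N\leq5$, or about domains diffeomorphic to the ball, which is the setting of \cite{CE}.
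\end{Remark}

\begin{thebibliography}{99}\small\itemsep0pt
\bibitem{AL} Armstrong S., Leitner F., Decomposable conformal holonomy in Riemannian signature, \emph{Math. Nachr.} \textbf{285} (2012), 150--163.
\bibitem{Bar} B\"ar C., Real Killing spinors and holonomy, \emph{Comm. Math. Phys.} \textbf{154} (1993), 509--521.
\bibitem{BdM} Boutet de Monvel L., Int\'egration des \'equations de Cauchy--Riemann induites formelles, S\'eminaire Goulaouic--Lions--Schwartz 1974--1975, Exp.~9.
\bibitem{Cal} Calabi E., M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{12} (1979), 269--294.
\bibitem{CD} Calderbank D.M.J., Diemer T., Differential invariants and curved Bernstein--Gelfand--Gelfand sequences, \emph{J. Reine Angew. Math.} \textbf{537} (2001), 67--103.
\bibitem{Cap02} \v Cap A., Parabolic geometries, CR-tractors, and the Fefferman construction, \emph{Differential Geom. Appl.} \textbf{17} (2002), 123--138.
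\bibitem{Cap08} \v Cap A., Infinitesimal automorphisms and deformations of parabolic geometries, \emph{J. Eur. Math. Soc.} \textbf{10} (2008), 415--437.
\bibitem{CG} \v Cap A., Gover A.R., CR-tractors and the Fefferman space, \emph{Indiana Univ. Math. J.} \textbf{57} (2008), 2519--2570.
\bibitem{CGH} \v Cap A., Gover A.R., Hammerl M., Holonomy reductions of Cartan geometries and curved orbit decompositions, \emph{Duke Math. J.} \textbf{163} (2014), 1035--1070.
\bibitem{CSS} \v Cap A., Slov\'ak J., Sou\v cek V., Bernstein--Gelfand--Gelfand sequences, \emph{Ann. of Math.} \textbf{154} (2001), 97--113.
\bibitem{CY} Cheng S.Y., Yau S.T., On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation, \emph{Comm. Pure Appl. Math.} \textbf{33} (1980), 507--544.
\bibitem{CE} Curry S.N., Ebenfelt P., Bounded strictly pseudoconvex domains in $\CC^2$ with obstruction flat boundary, \emph{Amer. J. Math.} \textbf{143} (2021), 265--306.
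\bibitem{DL} Di Scala A.J., Leistner T., Connected subgroups of ${\rm SO}(2,n)$ acting irreducibly on $\RR^{2,n}$, \emph{Israel J. Math.} \textbf{182} (2011), 103--121.
\bibitem{EXX} Ebenfelt P., Xiao M., Xu H., K\"ahler--Einstein metrics and obstruction flatness of circle bundles, \emph{J. Math. Pures Appl.} \textbf{177} (2023), 368--414.
\bibitem{Fef} Fefferman C., Monge--Amp\`ere equations, the Bergman kernel, and geometry of pseudoconvex domains, \emph{Ann. of Math.} \textbf{103} (1976), 395--416.
\bibitem{Gal} Gallot S., \'Equations diff\'erentielles caract\'eristiques de la sph\`ere, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{12} (1979), 235--267.
\bibitem{Gau} Gauduchon P., Structures de Weyl--Einstein, espaces de twisteurs et vari\'et\'es de type $S^1\times S^3$, \emph{J. Reine Angew. Math.} \textbf{469} (1995), 1--50.
\bibitem{GG} Gover A.R., Graham C.R., CR invariant powers of the sub-Laplacian, \emph{J. Reine Angew. Math.} \textbf{583} (2005), 1--27.
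\bibitem{Gr} Graham C.R., Higher asymptotics of the complex Monge--Amp\`ere equation, \emph{Compositio Math.} \textbf{64} (1987), 133--155.
\bibitem{HL} Habib G., Leitner F., Eigenvalue estimates of the Kohn--Dirac operator on CR manifolds, arXiv:2503.22450.
\bibitem{HSSS} Hammerl M., Somberg P., Sou\v cek V., \v Silhan J., On a new normalization for tractor covariant derivatives, \emph{J. Eur. Math. Soc.} \textbf{14} (2012), 1859--1883.
\bibitem{LM} Lee J.M., Melrose R., Boundary behaviour of the complex Monge--Amp\`ere equation, \emph{Acta Math.} \textbf{148} (1982), 159--192.
\bibitem{Le07} Leitner F., On transversally symmetric pseudo-Einstein and Fefferman--Einstein spaces, \emph{Math. Z.} \textbf{256} (2007), 443--459.
\bibitem{Le10} Leitner F., The collapsing sphere product of Poincar\'e--Einstein spaces, \emph{J. Geom. Phys.} \textbf{60} (2010), 1558--1575.
\bibitem{Le21} Leitner F., Invariant Dirac operators, harmonic spinors, and vanishing theorems in CR geometry, \emph{SIGMA} \textbf{17} (2021), 011, arXiv:2102.02477.
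\bibitem{Lich} Lichnerowicz A., Killing spinors, twistor-spinors and Hijazi inequality, \emph{J. Geom. Phys.} \textbf{5} (1988), 1--18.
\bibitem{Sch} Schoen R., On the conformal and CR automorphism groups, \emph{Geom. Funct. Anal.} \textbf{5} (1995), 464--481.
\bibitem{St} Stenzel M.B., Ricci-flat metrics on the complexification of a compact rank one symmetric space, \emph{Manuscripta Math.} \textbf{80} (1993), 151--163.
\bibitem{Web} Webster S.M., On the transformation group of a real hypersurface, \emph{Trans. Amer. Math. Soc.} \textbf{231} (1977), 179--190.
\end{thebibliography}

\end{document}
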